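\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title[Lagrangian laminations on Weinstein manifolds]{Stable/unstable Lagrangian laminations on Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\begin{abstract}
We show that every compactly supported symplectic automorphism of a Weinstein manifold of finite type is Hamiltonian isotopic, by an isotopy with noncompact support, to one that preserves a transversal pair of measured Lagrangian laminations. After a Hamiltonian isotopy, the iterates of any closed Lagrangian submanifold converge to these laminations, smoothly and in measure. In the exact case we also construct a compact limit, which is stratified by isotropic laminations. For automorphisms of Penner type we determine the least stretch factor of the compact limit. The transversal pair attains it as well when the Dehn twists alternate.
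\end{abstract}
\maketitle

\section{Introduction}

A pseudo-Anosov mapping class of a surface comes with a stretch factor $\lambda>1$ and two transversal measured laminations. The forward iterates of an essential simple closed curve, pulled tight and rescaled by powers of $\lambda$, tend to one lamination, and the backward iterates tend to the other \cite{Th}. Penner \cite{Pe} produced such classes as products of Dehn twists. We study this picture in dimension $2n\geq 4$, in the following terms.

\begin{definition}\label{def lamination}
Let $O$ be an open subset of a symplectic manifold of dimension $2n$, and let $B^k$ denote an open ball in $\R^k$.
\begin{enumerate}
\item A {\em $k$-dimensional lamination in $O$} is a closed subset $\cL$ of $O$, covered by smooth charts $B^k\times B^{2n-k}\subset O$ in which $\cL=B^k\times C$ with $C$ compact and totally disconnected. It is {\em isotropic} or {\em Lagrangian} if the slices $B^k\times\{y\}$, $y\in C$, are.
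\item A {\em transverse measure} $\mu$ assigns to each chart a finite measure with support $C$, compatibly with the changes of charts.
\item Let $k=n$ and let $L_m$ be closed $n$-dimensional submanifolds. We write $\lambda^{-m}L_m\to(\cL,\mu)$ {\em in $O$} if two conditions hold. First, each compact subset of $O\setminus\cL$ meets only finitely many $L_m$. Second, $\cL$ is covered by charts in each of which $L_m$ is, for large $m$, a finite union of graphs of maps $\gamma:B^n\to B^n$, the derivatives of the $\gamma$ of each positive order tend uniformly to zero, and $\lambda^{-m}\sum_\gamma\delta_{\gamma(0)}\to\mu$ weakly as finite measures.
\end{enumerate}
\end{definition}
In particular, (3) implies that $L_m$ converges to $\cL$ as closed subsets of $O$.

Dimitrov, Haiden, Katzarkov and Kontsevich \cite[Section 4]{DHKK} asked for symplectic automorphisms in higher dimensions with invariant transversal measured Lagrangian foliations. Lee \cite{Lee} took up the version with laminations. To an automorphism $\psi$ of generalized Penner type he associated a Lagrangian branched submanifold. His main theorem says that if $L$ is carried by it, then Hamiltonian isotopic copies of $\psi^m(L)$ converge as closed sets to a Lagrangian lamination. For other $\psi$, he assumes that a suitable branched submanifold is given. Gong, Wang and Xue \cite{GWX} considered products $\tau_1^{k_1}\cdots\tau_m^{k_m}$ with alternating signs along a chain of spheres. Using Pesin theory on an invariant surface, they obtained invariant families of stable and unstable Lagrangian submanifolds. Neither theorem provides transverse measures.

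Our first theorem needs no Dehn twists and no condition of being carried. Throughout, $X$ is a connected Weinstein manifold of finite type, i.e., the completion of a Weinstein domain, and $\dim X=2n\geq4$.

\begin{theorem}\label{thm pair}
Let $\psi$ be a compactly supported symplectic automorphism of $X$. There are a symplectic automorphism $g$ Hamiltonian isotopic to $\psi$, a number $\lambda>1$, and nonempty Lagrangian laminations $\cL^u,\cL^s$ in $X$ with transverse measures $\mu^u,\mu^s$, such that the following hold.
\begin{enumerate}
\item $\cL^u$ and $\cL^s$ are $g$-invariant and transversal, $g_*\mu^u=\lambda\mu^u$, and $g_*\mu^s=\lambda^{-1}\mu^s$.
\item If a closed Lagrangian submanifold $L$ meets $\cL^s$ and is transversal to it, then $\lambda^{-m}g^m(L)\to(\cL^u,c\mu^u)$ in $X$ for some $c>0$. The same holds for $g^{-1}$, with $u$ and $s$ exchanged.
\item Every closed Lagrangian submanifold is Hamiltonian isotopic to one that meets both laminations and is transversal to both.
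\end{enumerate}
\end{theorem}

Note that $g^m(L)$ is Hamiltonian isotopic to $\psi^m(L)$. The laminations are closed in $X$ and have no singularities, but they are not compact, and neither is the support of $g$. The latter cannot be avoided (Remark \ref{rmk support}). If the map is allowed to rescale $\omega$, the limit can be made compact.

\begin{theorem}\label{thm compact}
Let $\psi$ be a compactly supported exact symplectic automorphism of $X$. There are a diffeomorphism $f$ that multiplies $\omega$ by a constant, and a compact set $\cL=\cL^0\sqcup\dots\sqcup\cL^n$ with $f(\cL^k)=\cL^k$, such that the following hold.
\begin{enumerate}
\item $\cL^k$ is a $k$-dimensional isotropic lamination in the open set $X\setminus\bigcup_{j<k}\cL^j$, and $\cL^n\neq\varnothing$ has a transverse measure $\mu$ with $f_*\mu=\lambda\mu$, $\lambda>1$.
\item The set $\Sigma=\cL\setminus\cL^n$ has Hausdorff dimension less than $n$. Every closed Lagrangian submanifold has a Hamiltonian perturbation that misses $\Sigma$ and is transversal to $\cL^n$.
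\item For every closed exact Lagrangian submanifold $L$ there is $L_0$ such that $L_m=f^m(L_0)$ is Hamiltonian isotopic to $\psi^m(L)$ for all $m\geq0$, $L_m\to\cL$ in the Hausdorff metric, and $\lambda^{-m}L_m\to(\cL^n,c\mu)$ in $X\setminus\Sigma$ for some $c>0$.
\end{enumerate}
\end{theorem}

This convergence also takes place inside any symplectic manifold that contains the Weinstein domain (Remark \ref{rmk ambient}). Lemma \ref{lem obstruction} gives an obstruction to removing $\Sigma$.

The laminations above depend on choices, and they exist even for $\psi=\mathrm{id}$. What reflects $\psi$ is how small $\lambda$ can be. For $\psi$ of Penner type, let $\lambda_\psi$ be the leading eigenvalue of Penner's matrix, which does not depend on $n$.

\begin{theorem}\label{thm Penner}
Let $X$ be a plumbing space with core spheres $S_v$, and let $\psi$ be of Penner type.
\begin{enumerate}
\item For large $m$, $\dim HF^*(S_v,\psi^m(S_u))$ lies between two positive multiples of $\lambda_\psi^m$. If the conclusions of Theorem \ref{thm pair} or \ref{thm compact} hold, then $\lambda\geq\lambda_\psi$.
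\item Theorem \ref{thm compact} holds with $\lambda=\lambda_\psi$ and $\Sigma=\cL^0\cup\cL^1$.
\item If $\psi$ is alternating, Theorem \ref{thm pair} holds with $\lambda=\lambda_\psi$. In general, it holds for $\psi^N$ with $\lambda\leq C\lambda_\psi^N$, where $C$ is independent of $N\geq1$.
\end{enumerate}
\end{theorem}
The terminology is fixed in Section 2. The plumbing graph may have cycles and multiple edges, and the products from \cite{GWX} above are alternating. For plumbings along trees, the growth of Floer homology has been studied before; see \cite{BCJKL} for $n\geq3$ and \cite{GWX2} for $n=2$. We give a short proof of (1) for all graphs.

Finally, the laminations extend to foliations if singular hypersurfaces are allowed.

\begin{theorem}\label{thm foliation}
In Theorems \ref{thm pair} and \ref{thm Penner}\textup{(3)}, one can arrange the following. There is a closed $g$-invariant set $\mathcal{Z}$, disjoint from $\cL^u\cup\cL^s$ and locally contained in finitely many hypersurfaces, such that $X\setminus\mathcal{Z}$ carries two transversal $g$-invariant Lagrangian foliations. They contain $\cL^u$ and $\cL^s$ as unions of leaves, and they have smooth transverse measures which $g$ multiplies by $\kappa^n$ and $\kappa^{-n}$ for some $\kappa>1$.
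\end{theorem}

The number $\kappa^n$ is not $\lambda$, and we do not settle the question of \cite{DHKK} in its strong form, on a compact manifold with singularities of codimension two. We also do not know whether Theorem \ref{thm pair} holds with $\lambda=\lambda_\psi$ when $\psi$ is not alternating.

The method is to compose $\psi$ with a gradient-like flow for a long time. In the smooth category this idea is due to Smale and to Shub and Sullivan \cite{SS}, from whom we take the word ``fitted'', and the transverse measures are those of Ruelle and Sullivan \cite{RS}. For Theorem \ref{thm pair} we use a Hamiltonian flow coming from a Lefschetz fibration, and for Theorem \ref{thm compact} the Liouville flow. Limits of exact Lagrangians under conformally symplectic maps, in the spectral metric, were studied by Arnaud, Humili\`ere and Viterbo \cite{AHV}.

Section 2 contains preliminaries, and Section 3 treats fitted maps. Theorems \ref{thm pair}, \ref{thm compact} and \ref{thm foliation} are proved in Section 4, and Theorem \ref{thm Penner} in Section 5.

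\section{Preliminaries}

This section sets up plumbing spaces and Dehn twists and proves two local lemmas. The Hamiltonian flow of $H$ is $\dot q=\partial H/\partial p$, $\dot p=-\partial H/\partial q$.

\subsection{Plumbing spaces}\label{sec plumbing}

Take finitely many $n$-spheres $S_v$, at least two, each called {\em positive} or {\em negative}. We write $\alpha$ for a positive sphere and $\beta$ for a negative one. Glue small disk cotangent bundles $D^*S_v$ near finitely many {\em plumbing points}, each joining some $\alpha$ to some $\beta$. Near such a point, if $(q,p)$ are cotangent coordinates for $\alpha$, then $(p,-q)$ are cotangent coordinates for $\beta$. We assume that the resulting domain $P$ is connected. Let $Q_{uv}$ be the number of plumbing points joining $S_u$ to $S_v$, so that $Q_{vv}=0$, and let $d_v=\sum_uQ_{uv}$.

We need an explicit Weinstein structure. Choose a Morse function $h_v$ on $S_v$ with one maximum, $d_v-1$ critical points of index one, and local minima exactly at the plumbing points, where it is the square of the norm. Choose a Morse--Smale metric that is Euclidean in Morse charts. Let $\eta_v$ be $\nabla h_v$ times a positive function which equals $\frac14$ near the minima and decreases radially, within their charts, to a small constant. Then $\langle\nabla_w\eta_v,w\rangle\leq\frac12|w|^2$. If $\tilde\eta_v$ is the cotangent lift of $\eta_v$, the Liouville field
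\[Z=p\,\partial_p+\tilde\eta_v\]
on $D^*S_v$ therefore satisfies $Z|p|^2\geq|p|^2$. It equals $\frac12(q\,\partial_q+p\,\partial_p)$ near the plumbing points, so it is well defined on $P$.

The {\em plumbing space} $X$ is the completion of $P$, after rounding corners. Its skeleton is $\bigcup S_v$. The zeros of $Z$ are the critical points of the $h_v$, with the same indices, and $Z$ is linear and diagonal near them. The flow lines between zeros are those of the $\eta_v$, so $Z$ has a self-indexing exhausting Lyapunov function \cite{Sm}.

Near a plumbing point, the flow lines of $\eta_\alpha$ that end at points of index one are finitely many rays in $q$-space. Those of $\eta_\beta$ are rays in $p$-space. After a small rotation, we assume that
\begin{equation}\label{eq rays}
\text{none of the $q$-rays is orthogonal to one of the $p$-rays.}
\end{equation}

\subsection{Generalized Dehn twists}

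Let $S$ be a parametrized Lagrangian sphere, and identify a neighborhood with a disk cotangent bundle of the round sphere. Let $\vartheta:[0,\infty)\to\R$ be smooth, with $\vartheta(t)=\pi-t$ near $0$, $\vartheta'<0$ on $[0,1)$ and $\vartheta=0$ on $[1,\infty)$. The power $\tau_S^k$ of the Dehn twist moves $(q,p)$ by the unit speed geodesic flow for time $k\vartheta(|p|/\delta)$. It is exact. Up to compactly supported Hamiltonian isotopy, it is unchanged by varying $\delta$ or the neighborhood, or by a Hamiltonian isotopy of the parametrized sphere \cite{Se}.

\begin{definition}
An automorphism of a plumbing space is of {\em Penner type} \cite{Lee} if it is a product $\psi=t_\ell\circ\dots\circ t_1$ of the following kind. Each $t_j$ is $\tau_{S_{v_j}}^{k_j}$ if $S_{v_j}$ is positive and $\tau_{S_{v_j}}^{-k_j}$ if it is negative, where $k_j\geq1$, and every sphere occurs. It is {\em alternating} if any two intersecting spheres occur alternately in the cyclic sequence $v_1,\dots,v_\ell$.
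\end{definition}

For example, $\psi$ is alternating if each sphere occurs once. Let $E_v$ be the projection onto the $v$-th coordinate. {\em Penner's matrix} is
\[A_\psi=(I+k_\ell E_{v_\ell}Q)\cdots(I+k_1E_{v_1}Q).\]
Since $A_\psi\geq I+Q$ entrywise, it is primitive, with spectral radius $\lambda_\psi>1$.

\begin{lemma}\label{lem twist}
Let $k\neq0$. Let $L,L'$ be properly embedded Lagrangian submanifolds, with $L\cap L'$ finite and $L,L',S$ pairwise transversal. Suppose that near each point of $L\cap L'\cap S$ there are Darboux coordinates with
\[S=\{p=0\},\qquad L=\{q=0\},\qquad L'=\{q=-cp\},\qquad ck>0.\]
Then $\tau_S^k$ has a representative $t$, preserving $S$ and supported arbitrarily near it, such that $t(L)\pitchfork L'$ and
\[\#(t(L)\cap L')=\#(L\cap L')+|k|\,\#(L\cap S)\,\#(S\cap L')-2\,\#(L\cap L'\cap S).\]
The formula holds for each pair of components of $L$ and $L'$. If there are no triple points, one $t$ serves for finitely many $L'$.
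\end{lemma}

\begin{proof}
Choose the neighborhood of $S$ so that $L$ is a union of fibers and no two points of $(L\cup L')\cap S$ are antipodal. At the triple points, arrange that the given coordinates are cotangent coordinates over geodesic normal coordinates; this may rescale $c$ by a positive factor.

Let $z\in L\cap S$ and $z'\in L'\cap S$ be distinct. Exactly $|k|$ geodesics from $z$ to $z'$ are shorter than $|k|\pi$, and $z'$ is not conjugate to $z$. So over a neighborhood of $z'$, the image $t(T_z^*S)$ consists of $|k|$ graphs. They tend to the zero section in $C^1$ as $\delta\to0$, so each meets $L'$ once, transversally. This proves the lemma if there are no triple points.

Let $z$ be a triple point and $k=\pm1$. Near $z$, the points of $t(T_z^*S)$ have $p\neq0$, and $q$ is a nonnegative multiple of $kp$. None of them lies on $L'$, which is what the formula says. Moreover $t(L)\cap L'\cap S=\varnothing$. If $|k|>1$, apply one twist in this way and then the other $|k|-1$ by the first case.
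\end{proof}

\subsection{A local normal form}

A diffeomorphism is {\em conformal} if it multiplies $\omega$ by a positive constant. Split Darboux coordinates as $(x,y)\in\R^k\times\R^{2n-k}$ with $x=(q_1,\dots,q_k)$, and put $E=\{y=0\}$ and $F=\{x=0\}$.

\begin{lemma}\label{lem normal}
Let $h$ be a conformal germ with $h(0)=0$ and $h(E)\pitchfork F$. There is a Hamiltonian diffeomorphism $\chi$, supported arbitrarily near $0$, such that $\chi h(x,y)=(Mx,M'y)$ near $0$ for linear maps $M,M'$, and $\chi$ creates no new intersection of $h(E)$ with $F$. If $k=n$ and $h$ is symplectic, one can take $M=M'\in O(n)$.
\end{lemma}

\begin{proof}
After composing with a homothety, $h$ is symplectic. The germs $z\mapsto t^{-1}h(tz)$ join $h$ to its derivative. The linear symplectic maps $G$ with $G(E)\pitchfork F$ form the open Bruhat cell $N_F\cdot(GL_k\times Sp_{2n-2k})\cdot N_E$. Here $N_E$ and $N_F$ are the unipotent radicals of the stabilizers of $E$ and $F$, and the middle factor preserves both subspaces. The radicals are connected, and $GL_n$ retracts onto $O(n)$. So there is a path of symplectic germs $h_t$ from $h$ to a map of the required form, with $h_t(E)\pitchfork F$ throughout. For some $\epsilon>0$ independent of $t$, we have $\operatorname{dist}(z,F)\geq2\epsilon|z|$ for $z\in h_t(E)$ near $0$.

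Subdivide the path so that the derivative of each $h_{t_{i+1}}h_{t_i}^{-1}$ at $0$ is very close to the identity. Cutting off its generating function at a small scale gives a Hamiltonian diffeomorphism with the same germ, which moves each $z$ by at most $\epsilon|z|$. It cannot move a nonzero point of $h_{t_i}(E)$ into $F$. Let $\chi$ be the composition of these maps, taken with successively smaller supports.
\end{proof}

\section{Fitted maps}

Section 3.1 describes the flows that we use. In Section 3.2 we combine such a flow with a given map to obtain an affine horseshoe, and in Section 3.3 we study its laminations.

\subsection{Slabs and boxes}

Let $\xi$ be a complete vector field on $X$ whose flow $\phi_t$ is conformal, and let $\rho:X\to\R$ be smooth.

\begin{definition}\label{def slab}
The set $\{a\leq\rho\leq b\}$ is a {\em slab of index $k$} if the following hold.
\begin{enumerate}
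\item It contains finitely many zeros $o_i$ of $\xi$, all with $a<\rho(o_i)<b$. Each has Darboux coordinates $(x,y)\in\R^k\times\R^{2n-k}$ as in Section 2.3, in which the flow is linear and diagonal, expands $x$ and contracts $y$.
\item On the slab minus any neighborhood of the zeros, $\xi\rho$ is bounded above by a negative constant.
\item No nonconstant orbit runs from one of the $o_i$ to one of the $o_j$.
\end{enumerate}
\end{definition}

Fix a slab, and put $Y=\{\rho\leq b\}$ and $U=\{\rho\leq a\}$. Both sets are forward invariant. By (2), an orbit segment in the slab spends a uniformly bounded time outside any neighborhood of the zeros. Hence all long segments in the slab lie in one compact set, and a half-orbit in the slab converges to a zero. By (3), the unstable and stable manifolds $W^u(o_i)$ and $W^s(o_i)$ meet the slab in compact disks.

Let $R_i=D^k\times D^{2n-k}$ be the {\em box} $\{|x|\leq\delta,\ |y|\leq\delta\}$ around $o_i$. We take the boxes disjoint and interior to the slab, and put $R=\bigcup R_i$.

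\begin{lemma}\label{lem boxes}
For each neighborhood $N$ of the $o_i$, we have $\phi_T(Y)\setminus\phi_{-T}(U)\subset N$ for large $T$. If $\delta$ is small, an orbit that leaves $R$ never returns to $R$.
\end{lemma}

\begin{proof}
If $z\in\phi_T(Y)\setminus\phi_{-T}(U)$, then $\phi_{[-T,T]}(z)$ lies in the slab. As $T\to\infty$, such points stay in a compact set. A limit of them has its whole orbit in the slab, so it is a zero by (3). This proves the first claim.

An orbit that leaves $R_i$ goes on, without meeting $R$, to a point $z$ on the boundary of a fixed larger box. Suppose that it later returns to $R$. The segment between the two visits lies in the slab, and the times from its two ends to $z$ tend to infinity as $\delta\to0$. This contradicts the first claim.
\end{proof}

Fix such a $\delta$. Fix also $T_0>0$ so that $Y'=\phi_{T_0}(Y)$ and $U'=\phi_{-T_0}(U)$ satisfy $Y'\setminus U'\subset\Int R$. Note that $Y'\subset\Int Y$ and $U\subset\Int U'$.

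\subsection{Construction of fitted maps}

\begin{definition}\label{def fitted}
A conformal diffeomorphism $f$ is {\em fitted} to the slab, with matrix $A$, if the following hold.
\begin{enumerate}
\item $f(Y)\subset Y'$ and $f(U')\subset U$.
\item $R_i\cap f^{-1}(R_j)$ is the disjoint union of $A_{ji}$ sets $V_e\times D^{2n-k}$ with $V_e\subset\Int D^k$. On each of them,
\[f(x,y)=(u_e(x),s_e(y)),\]
where $u_e:V_e\to D^k$ is an affine bijection and $s_e:D^{2n-k}\to\Int D^{2n-k}$ is affine.
\item The maps $u_e^{-1}$ and $s_e$ have Lipschitz constants less than $(\sum_{i,j}A_{ji})^{-1}$.
\end{enumerate}
\end{definition}

We regard $e$ as an edge from $i$ to $j$ in a directed graph. By (1),
\begin{equation}\label{eq isolating}
z\in Y,\ f^m(z)\notin U\quad\Longrightarrow\quad f^l(z)\in\Int R\ \text{ for }0<l<m.
\end{equation}
The same reasoning applies to a sequence of different fitted maps. So a composition of fitted maps is fitted, and its matrix is the product of their matrices.

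\begin{lemma}\label{lem fitting}
Let $h$ be a conformal diffeomorphism with $h(Y)\subset Y$, $h(U)\subset U$ and $h(W^u(o_i))\pitchfork W^s(o_j)$ for all $i,j$. There is a Hamiltonian diffeomorphism $\chi$, compactly supported in the interior of the slab, such that for all large $T$ the map $\phi_T\chi h\phi_T$ is fitted, with matrix
\[A_{ji}=\#\big(h(W^u(o_i))\cap W^s(o_j)\big).\]
\end{lemma}

\begin{proof}
The intersection points and their preimages under $h$ lie in the interior of the slab, so they are finite in number. We index them by $e$. Take $s$ large and put $h_1=\phi_sh\phi_s$. Then $e$ corresponds to a point $z_e=(a_e,0)\in\Int R_i$ with $h_1(z_e)=(0,b_e)\in\Int R_j$. By Lemma \ref{lem normal} we can modify $h_1$, without creating new intersections, so that
\[h_1(x,y)=\big(M_e(x-a_e),\ b_e+M_e'y\big)\quad\text{near }z_e.\]
This replaces $h$ by $\chi h$, with $\chi$ supported near the intersection points. We show that $f=\phi_Th_1\phi_T$ is fitted for large $T$. Condition (1) holds as soon as $T\geq T_0$.

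Write the flow in $R_i$ as $(e^{tP_i}x,e^{-tP_i'}y)$, and put
\[u_e(x)=e^{TP_j}M_e(e^{TP_i}x-a_e),\qquad s_e(y)=e^{-TP_j'}(b_e+M_e'e^{-TP_i'}y),\qquad V_e=u_e^{-1}(D^k).\]
As $T\to\infty$, the set $\phi_T(V_e\times D^{2n-k})$ shrinks to $z_e$. So the sets $V_e\times D^{2n-k}$ are disjoint, $f=(u_e,s_e)$ on them, and the inclusions in (2) and the bound in (3) hold.

It remains to see that these sets fill $R\cap f^{-1}(R)$. Let $z\in R\cap f^{-1}(R)$ and $z'=\phi_T(z)$. The backward orbit of $z'$ and the forward orbit of $h_1(z')$ stay in the slab for time $T$. So, as $T\to\infty$, such points $z'$ stay in a compact set and accumulate only at the $z_e$. For large $T$, then, $z'$ is near some $z_e$, and $z',h_1(z')\in R$. By Lemma \ref{lem boxes}, the segments from $z$ to $z'$ and from $h_1(z')$ to $f(z)$ do not leave their boxes. Hence $f(z)$ is given by $(u_e,s_e)$, and $z\in V_e\times D^{2n-k}$.
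\end{proof}

\subsection{The laminations of a fitted map}

For a fitted map $f$, put
\[\cL^u=\bigcap_{m\geq0}f^m(Y)\setminus\bigcap_{m\geq0}f^m(U),\qquad
\cL^s=\bigcup_{m\geq0}f^{-m}(Y)\setminus\bigcup_{m\geq0}f^{-m}(U),\]
and $O=X\setminus\bigcap_m f^m(U)$. These sets are $f$-invariant, $O$ is open, and $\cL^u$ is closed in $O$. By \eqref{eq isolating}, $z\in\cL^u$ if and only if $f^{-m}(z)\in R$ for all large $m$. Likewise, $z\in\cL^s$ if and only if $f^m(z)\in R$ for all large $m$.

\begin{lemma}\label{lem lamination}
$\cL^u$ is a $k$-dimensional isotropic lamination in $O$, of Hausdorff dimension less than $k+1$. If $A$ is primitive with spectral radius $\lambda$, then $\cL^u$ has a transverse measure $\mu$ with $f_*\mu=\lambda\mu$.
\end{lemma}

\begin{proof}
For an edge path $\sigma$ from $i$ to $j$, let $u_\sigma$ and $s_\sigma$ be the compositions of the $u_e$ and $s_e$ along it. Call $s_\sigma(D^{2n-k})$ the {\em cylinder} of $\sigma$. Paths of a given length ending at $j$ have disjoint cylinders, because $f$ is injective. By \eqref{eq isolating},
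\[\cL^u\cap R_j=R_j\cap\bigcap_{m\geq0}f^m(R)=D^k\times C_j,\]
where $C_j$ consists of the points that lie in cylinders of all lengths. The set $C_j$ is compact and totally disconnected, and by Definition \ref{def fitted}(3) its upper box dimension is less than $1$. The charts $f^m(\Int R_j)$, $m\in\Z$, cover $\cL^u$. This proves the first claim.

Let $Aw=\lambda w$ with $w>0$. Define a measure $\mu_j$ on $C_j$ by giving mass $\lambda^{-l}w_i$ to the cylinder of each path of length $l$ from $i$ to $j$. This is consistent because $Aw=\lambda w$. Use $\lambda^{-m}\mu_j$ in the chart $f^m(\Int R_j)$. By \eqref{eq isolating}, the changes of charts are the maps $(u_\sigma,s_\sigma)$ and their inverses, so they preserve these measures. Finally, $f$ carries the $m$-th chart to the $(m+1)$-st, so $f_*\mu=\lambda\mu$.
\end{proof}

In the same way $\cL^s\cap R_i=C_i'\times D^{2n-k}$, where $C_i'$ has upper box dimension less than $1$, and the same charts cover $\cL^s$. In particular $\cL^u$ and $\cL^s$ are transversal.

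\begin{lemma}\label{lem convergence}
Suppose that $k=n$, that $A$ is primitive, and that $\bigcup_mf^{-m}(Y)=X$. If a closed $n$-dimensional submanifold $L$ meets $\cL^s$ and is transversal to it, then $\lambda^{-m}f^m(L)\to(\cL^u,c\mu)$ in $O$ for some $c>0$.
\end{lemma}

\begin{proof}
Replacing $L$ by an iterate, we assume $L\subset Y'$. Then $f^m(L)\subset f^m(Y)$, and these decreasing closed sets eventually miss any compact subset of $O\setminus\cL^u$.

The compact sets $L\cap f^{-m}(R)$, $m\geq1$, lie in $Y'\setminus U'\subset\Int R$. By \eqref{eq isolating}, they decrease to $L\cap\cL^s$. By transversality, there is $m_0$ such that $x|_L$ is a local diffeomorphism at every point of $L\cap f^{-m_0}(R)$. This set is the union of the sets $L\cap(V_\sigma\times D^n)$, where $\sigma$ has length $m_0$ and $V_\sigma=u_\sigma^{-1}(D^n)$. Each of them is a finite covering of the ellipsoid $V_\sigma$, hence a union of graphs. So $f^{m_0}(L)\cap R_i$ consists of $\nu_i$ graphs of smooth maps $\gamma:D^n\to D^n$, and the vector $\nu$ is nonzero.

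By \eqref{eq isolating} again, $f^{m_0+m}(L)\cap R$ consists of the graphs of the maps $s_\sigma\gamma u_\sigma^{-1}$, with $\sigma$ of length $m$. Their derivatives of each positive order tend to zero. The cylinder of a path of length $l$ starting at $i$ contains $(A^{m-l}\nu)_i$ of these graphs. By the Perron--Frobenius theorem, this number is asymptotic to $c'\lambda^{m-l}w_i$, with $c'>0$ independent of the path. This gives the convergence in the boxes, and invariance gives it in the other charts.
\end{proof}

\begin{lemma}\label{lem generic}
A Baire generic small Hamiltonian perturbation of a closed Lagrangian submanifold $L$ is transversal to $\cL^u$ and $\cL^s$ if $k=n$, and is disjoint from $\cL^u$ if $k<n$.
\end{lemma}

\begin{proof}
We treat $\cL^u$; the case of $\cL^s$ is the same. In a chart, we need $C_j\subset\R^{2n-k}$ to contain no critical value of $y|_L$. The set $K$ of critical values has Hausdorff dimension at most $2n-k-1$ \cite[3.4.3]{Fe}. Since $C_j$ has upper box dimension less than $1$, the set of differences $C_j-K$ has measure zero. So almost every translation in $y$ works, and a small translation can be cut off to a Hamiltonian diffeomorphism. Thus the condition is open and dense over each compact part of a chart. Countably many such parts cover $\cL^u$.
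\end{proof}

\section{Construction of Lagrangian laminations}

We apply Section 3 to two flows, one Hamiltonian and one Liouville. For either flow, a compactly supported symplectic automorphism $\psi$ is in {\em general position} if $\psi(W^u(o))\pitchfork W^s(o')$ for all zeros $o,o'$. Then $A(\psi)$ denotes the matrix with entries
\[A(\psi)_{o'o}=\#\big(\psi(W^u(o))\cap W^s(o')\big),\]
indexed by the zeros of index $n$.

\begin{definition}\label{def presentation}
A {\em presentation} of $\psi$ is a factorization $\psi_\ell\circ\dots\circ\psi_1$ of $\psi$, up to compactly supported Hamiltonian isotopy, such that each $\psi_j$ is compactly supported and in general position, and $A(\psi_\ell)\cdots A(\psi_1)$ is primitive with spectral radius $\lambda>1$. For the Liouville flow we also require the $\psi_j$ to be exact.
\end{definition}

Both flows will have a zero of index $n$, and for both the sets $\psi(W^u(o))\cap W^s(o')$ will lie in a compact set. So every $\psi$ has a presentation with $\ell=1$. Indeed, a compactly supported Hamiltonian diffeomorphism can move finitely many points and symplectic frames at will, so we can create two transversal intersection points for each pair of zeros of index $n$. A generic small perturbation then gives general position, and all entries of $A(\psi)$ are at least $2$.

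We will prove Theorems \ref{thm pair} and \ref{thm compact} with $\lambda$ taken from {\em any} presentation.

\subsection{Escaping flows}

\begin{definition}
An {\em escaping flow} is a complete Hamiltonian flow $\phi_t$ with at least one zero, together with a function $\rho$, such that Definition \ref{def slab} holds for $a=-\infty$, $b=\infty$, $k=n$, and $\phi_t(x,y)=(e^tx,e^{-t}y)$ near each zero.
\end{definition}

Its stable and unstable manifolds are properly embedded Lagrangian planes, which meet one another only at the zeros.

\begin{lemma}\label{lem escaping}
$X$ has an escaping flow.
\end{lemma}

\begin{proof}
By Giroux and Pardon \cite[Theorem 1.10]{GP}, every Weinstein domain is deformation equivalent to the total space of an abstract Weinstein Lefschetz fibration. After a stabilization, it has at least one vanishing cycle. Realize it as an exact Lefschetz fibration (\cite[Lemma 16.9]{Se}, \cite[Section 8]{BEE}) and complete the fiber and the base \cite[Section 2]{Mc}. Deformation equivalent domains have symplectomorphic completions \cite{CE}. So we obtain $\pi:X\to\C$ with the following properties.
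\begin{itemize}
\item The fibers are symplectic away from finitely many critical points. Near these, $\pi$ is a holomorphic Morse function for a compatible complex structure. The critical values have distinct imaginary parts.
\item Outside a subset on which $\pi$ is proper, $X$ is the symplectic product of the end of the fiber and $\C$, with a constant area form on $\C$. Over the complement of a disk, $X$ is locally such a product with the whole fiber.
\end{itemize}

Let $\xi$ be the Hamiltonian field of $H=\operatorname{Im}\pi$, and let $\rho=-\operatorname{Re}\pi$. At regular points, $\xi$ is nonzero, is $\omega$-orthogonal to the fibers, and preserves $H$. Hence $\xi\rho\neq0$ there. Outside a compact set, $\xi$ is the lift of a constant vector field on $\C$ in the product structures above. So $\xi$ is complete, and $\xi\rho$ is bounded away from zero at infinity.

Near a critical point $o$ there are Darboux coordinates $z=x+iy$ with $\pi=\pi(o)+\sum a_jz_j^2+O(|z|^3)$, $a_j>0$. The Hamiltonian fields of $H$ and of $H'=H(o)+x\cdot y$ both decrease $\rho$ at a rate at least $c|z|^2$, with $c>0$. In particular $\xi\rho<0$ at all regular points. Replace $H$ by $H+\chi(H'-H)$, where $\chi$ is a cut-off function with small support, equal to $1$ near $o$, with $|z||d\chi|\leq\epsilon$. The term containing $d\chi$ changes $\xi\rho$ by $O(\epsilon|z|^2)$, so $\xi\rho$ stays negative away from $o$. The flow now has the required form near the zeros. No orbit joins two zeros, because $H$ is conserved and $\rho$ decreases.
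\end{proof}

\subsection{Proof of Theorem \ref{thm pair}}

Fix an escaping flow and a presentation of $\psi$. Take a slab $\{|\rho|\leq b\}$ whose interior contains the zeros and the supports of the $\psi_j$. Lemma \ref{lem fitting} gives fitted maps $g_j=\phi_T\chi_j\psi_j\phi_T$. The inverse of $\chi_j\psi_j$ is also in normal form at the intersection points. So for large $T$, $g_j^{-1}$ is fitted for $(-\xi,-\rho)$, with the same boxes and the transposed matrix. Put $g=g_\ell\circ\dots\circ g_1$. It is symplectic and Hamiltonian isotopic to $\psi$.

We have $g=\phi_{2\ell T}$ on $U$ and $g^{-1}=\phi_{-2\ell T}$ on $X\setminus Y$. Hence, for large $m$, any given compact set misses $g^m(U)$ and lies in $g^{-m}(Y)$. So $O=X$, and Lemmas \ref{lem lamination} and \ref{lem convergence} apply to $g$. They apply equally to $g^{-1}$, whose unstable lamination is $\cL^s$. This proves (1) and (2). For (3), move two points of the submanifold so that it meets a leaf of each lamination transversally, and then use Lemma \ref{lem generic}. \qed

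\begin{remark}\label{rmk support}
No compactly supported $g$ satisfies (2) and (3), and neither does a symplectic automorphism of a manifold of finite volume. Indeed, recurrent points would be dense. Adding to $L$ a small torus through a recurrent point outside the laminations would then contradict (2).
\end{remark}

\subsection{Proof of Theorem \ref{thm compact}}

Up to exact symplectomorphism, $X$ is the completion of a domain built from standard Weinstein handles, attached in order of index \cite{CE}. After adding a cancelling pair, there is at least one handle of index $n$. For a plumbing space we use the structure of Section \ref{sec plumbing} instead. Let $\xi$ be the negative of the Liouville field, and let $\rho$ be a self-indexing exhausting Lyapunov function. Fix a presentation of $\psi$. Put $Y_{-1}=\varnothing$ and $Y_k=\{\rho\leq k+\frac12\}$ for $0\leq k<n$. Let $Y_n$ be a large sublevel set, containing the supports of the $\psi_j$. Each pair $(Y_k,Y_{k-1})$ is the pair $(Y,U)$ of a slab of index $k$.

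The compact set $K_k=\bigcap_s\phi_s(Y_k)$ is the union of the unstable manifolds of the zeros of index at most $k$. By general position and dimension, $\psi_j(K_k)$ misses the stable manifolds of the zeros of larger index. So a neighborhood of $\psi_j(K_k)$ flows into $Y_k$. Hence, for large $s$, the map $\phi_s\psi_j\phi_s$ sends each $Y_k$ into itself.

Apply Lemma \ref{lem fitting} to this map in all the slabs. The corrections $\chi$ are supported in different slabs, so they do not interfere. We get a map $f_j$ that is fitted to every slab. Put
\[f=f_\ell\circ\dots\circ f_1,\qquad\cL=\bigcap_mf^m(Y_n),\]
and let $\cL^k$ be the unstable lamination of the $k$-th slab. Lemmas \ref{lem lamination} and \ref{lem generic} give (1) and (2).

The map $f$ is joined to $\psi$ by a path of diffeomorphisms that preserve the Liouville form up to a positive factor and an exact form. If $L$ is closed and exact, then $f^m(L)$ and $\psi^m(L)$ are therefore isotopic through exact Lagrangians, hence Hamiltonian isotopic.

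To choose $L_0$, take the central disks $D^k\times\{0\}$ of all boxes of all indices, slightly enlarged. They are disjoint and isotropic. A Hamiltonian isotopy shrinks each of them within itself and then moves it into $L$. Applying the inverse isotopy to $L$, we may assume that $L$ contains these disks. Let $L_0$ be a small perturbation that is transversal to the stable lamination of the top slab (Lemma \ref{lem generic}). It still contains a graph over $D^k$ in every box, so it meets that lamination. Points outside $Y_n$ follow the flow until they enter $Y_n$, so $\bigcup_mf^{-m}(Y_n)=X$. Lemma \ref{lem convergence} now gives the convergence in $X\setminus\Sigma$.

Finally, $f^m(L_0)$ eventually lies in any neighborhood of $\cL$. Conversely, in each box it contains a graph over $D^k$ in every cylinder of length $m$. So every point of $\cL^k$ in a box is the limit of a sequence $z_m\in f^m(L_0)$. The set of such limits is $f$-invariant, so it is all of $\cL$. This proves convergence in the Hausdorff metric. \qed

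\begin{remark}\label{rmk ambient}
Let $X$ be the completion of $W$, and suppose that $\Int W$ contains $L$ and the support of $\psi$. The Liouville flow of $W$ moves $\cL$ and all the $L_m$ into $\Int W$ in finite time. It also compresses any exact isotopy into $\Int W$. So the images of the $L_m$ are Hamiltonian isotopic to $\psi^m(L)$ within $\Int W$, and the convergence holds in every symplectic manifold that contains $W$. This covers automorphisms of Penner type on an arbitrary symplectic manifold, with $W$ a plumbing neighborhood of the spheres.
\end{remark}

\subsection{Proof of Theorem \ref{thm foliation}}

Construct $g$ as in Section 4.2, using the last sentence of Lemma \ref{lem normal}. Then $u_e$ and $s_e$ have linear parts $\kappa M_e$ and $\kappa^{-1}M_e$, with $M_e\in O(n)$ and $\kappa>1$ independent of $e$.

On $g^m(\Int R_j)$ use the Darboux coordinates $(\kappa^mx,\kappa^{-m}y)\circ g^{-m}$. By \eqref{eq isolating}, the changes of coordinates have the form $(Mx+a,My+b)$ with $M\in O(n)$. So the foliations $\{y=\mathrm{const}\}$ and $\{x=\mathrm{const}\}$, with transverse measures $|dy|$ and $|dx|$, are well defined on $V=\bigcup_{m\in\Z}g^m(\Int R)$. They have the required properties there, and $V\supset\cL^u\cup\cL^s$.

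Every compact subset of $X\setminus\cL^s$ is eventually mapped into $U$ and then escapes to infinity. So $\Z$ acts freely and properly on $X\setminus\cL^s$, and the quotient is a symplectic manifold. Cover the quotient by a locally finite family of closed Darboux balls, and remove their boundary spheres. Each remaining component lies in one of the balls. Use the coordinates of that ball on one lift of the component, and transport them to the other lifts by the rule above. This defines the foliations outside $\overline V$, away from the lifted spheres.

Let $\mathcal{Z}$ be the union of $\partial V$ and the parts of the lifted spheres outside $V$. A point outside $\cL^u\cup\cL^s$ has a neighborhood whose forward iterates eventually lie in $U$ and whose backward iterates eventually miss $Y$. This neighborhood meets only finitely many of the sets $g^m(R)$. So $\partial V$ is locally contained in finitely many faces of these sets. \qed

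\section{Penner type and Lagrangian Floer homology}

In this section $X$ is a plumbing space and $\psi=t_\ell\circ\dots\circ t_1$ is of Penner type. We bound $\lambda$ from below by Floer homology, and then construct presentations that attain the bound.

\subsection{The lower bound}

Choose a Lagrangian plane field on $X$ that is transversal to the spheres and equals $\{p=q\}$ at the plumbing points. It exists because the Lagrangian planes transversal to a given one form a contractible space. It grades $X$ and the spheres, and all plumbing points get the same degree. After shifting the positive spheres, each $HF^*(\alpha,\beta)$ has dimension $Q_{\alpha\beta}$ and lies in degree $1$.

Let $\cA$ be a minimal, strictly unital model for the subcategory of the Fukaya category, over $\C$, formed by the spheres. Let $x_v$ generate $HF^n(S_v,S_v)$, and let $J$ be spanned by the $x_v$ and the spaces $HF^*(\alpha,\beta)$. All products $\mu^d$ of elements of $J$ vanish. Indeed, for $d\geq2$ such a product lies either in $HF^*(S_v,S_v)$ in degree $d(n-1)+2>n$, or in $HF^*(\alpha,\beta)$ in degree $(d-1)(n-1)+2>1$. So $J$ and the units span a subcategory $\cA^+$, which is an ordinary graded category with $J^2=0$. It contains all morphisms out of a positive sphere and all morphisms into a negative sphere.

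Call a twisted complex $K=\bigoplus_vM_v\otimes S_v$ {\em reduced} if the entries of its differential lie in $J$. Here the $M_v$ are graded vector spaces. The {\em weight} of $K$ is $w=(\dim M_v)_v$.

\begin{lemma}\label{lem Floer}
Let $K$ be reduced, of weight $w$. Then
\[(Qw)_v\leq\dim HF^*(S_v,K)\leq(Qw)_v+2w_v.\]
Moreover, $\tau_\alpha(K)$ and $\tau_\beta^{-1}(K)$ are isomorphic to reduced complexes of weights $(I+E_\alpha Q)w$ and $(I+E_\beta Q)w$.
\end{lemma}

\begin{proof}
We have $\hom(\alpha,K)=M_\alpha\cdot1\oplus M_\alpha'$, where
\[M_\alpha'=M_\alpha\cdot x_\alpha\oplus\bigoplus_\beta M_\beta\otimes HF^*(\alpha,\beta),\qquad\dim M_\alpha'=w_\alpha+(Qw)_\alpha.\]
The differential maps $M_\alpha\cdot1$ into $M_\alpha'$ and vanishes on $M_\alpha'$. This gives the inequalities for $\alpha$.

By Seidel's theorem \cite[Corollary 17.17]{Se}, $\tau_\alpha(K)$ is the cone of the evaluation map $\hom(\alpha,K)\otimes\alpha\to K$. This is a complex over $\cA^+$. All entries outside $J$ start at the summand $(M_\alpha\cdot1)\otimes\alpha$, which maps identically onto $M_\alpha\otimes\alpha\subset K$. Cancel these two summands by Gaussian elimination. Each new term has as a factor another entry ending at $M_\alpha\otimes\alpha$, so it lies in $J$. The result is reduced, and $M_\alpha$ has been replaced by $M_\alpha'[1]$.

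The case of $\beta$ is dual. One uses $\hom(K,\beta)$, the formula
\[\tau_\beta^{-1}(K)=\operatorname{Cone}\big(K\to\hom(K,\beta)^\vee\otimes\beta\big)[-1],\]
and the Poincar\'e duality $HF^i(\beta,K)\cong HF^{n-i}(K,\beta)^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Penner}\textup{(1)}]
Since $Q_{vv}=0$, we have $(I+E_vQ)^k=I+kE_vQ$. So $\psi^m(S_u)$ is represented by a reduced complex whose weight is the $u$-th column of $A_\psi^m$. Lemma \ref{lem Floer} and the Perron--Frobenius theorem give the first claim.

Either theorem provides Lagrangians $L_m$, Hamiltonian isotopic to $\psi^m(S_u)$, such that $\lambda^{-m}L_m$ converges to a measured lamination in an open set $O$. It also provides a Hamiltonian isotopic copy $L'\subset O$ of $S_v$ that is transversal to the lamination. In a chart, a small piece of $L'$ meets each nearly horizontal graph at most once, and transversally. By compactness of $L'$, for large $m$ the intersection $L_m\cap L'$ consists of $O(\lambda^m)$ transversal points. Hence $\lambda\geq\lambda_\psi$.
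\end{proof}

\begin{lemma}\label{lem obstruction}
Let $L_m$ be Hamiltonian isotopic to $\psi^m(S_u)$. There is no compact Lagrangian lamination $\cL\neq\varnothing$ with $\check H^1(\cL;\Z)=0$ such that $\lambda^{-m}L_m\to(\cL,\mu)$ in $X$.
\end{lemma}

\begin{proof}
Suppose there is one. The phase of its tangent planes is a map $\cL\to S^1$, which lifts to $\R$. So the phase has a bounded lift on a neighborhood of these planes in the Lagrangian Grassmannian. The $L_m$ are connected, and for large $m$ their tangent planes lie in this neighborhood. So their gradings have uniformly bounded oscillation. Hence $\bigoplus_vHF^*(S_v,L_m)$ is supported in an interval of degrees of bounded length.

On the other hand, take the reduced complex $K$ for $L_m$, with $m$ large. Let $a$ be the top degree of some $M_\alpha$, and $b$ the bottom degree of some $M_\beta$. Since $n\geq2$, the top part of $M_\alpha\cdot x_\alpha$ contains no nonzero coboundary, so $HF^{a+n}(\alpha,K)\neq0$. Dually, $HF^b(\beta,K)\neq0$. By the proof of Lemma \ref{lem Floer}, each $\tau_\alpha$ raises $a$ by at least $n-1$, each $\tau_\beta^{-1}$ lowers $b$ by at least $n-1$, and no twist changes them otherwise. So $a-b\to\infty$, a contradiction.
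\end{proof}

If the plumbing graph is a tree, the set $\cL$ of Section 4.3 is a nested intersection of simply connected domains, so $\check H^1(\cL;\Z)=0$. Thus no such attractor can be a smooth limit without a singular set.

\subsection{Proof of Theorem \ref{thm Penner}(2)}

For the Liouville flow of Section \ref{sec plumbing}, the zeros have index $0$, $1$ or $n$, so $\Sigma=\cL^0\cup\cL^1$. The zeros of index $n$ are the maxima $o_v$. The manifold $W^u(o_v)$ is the open cell of $S_v$. The cocore $W^s(o_v)$ is properly embedded, and meets the skeleton only at $o_v$, transversally.

By Lemma \ref{lem twist}, $t_j$ has a representative for which the intersections $t_j(S_u)\cap W^s(o_v)$ are transversal and are counted by the matrix $I+k_jE_{v_j}Q$. A generic small perturbation puts it in general position. These numbers do not change, and the images of the lower cells then miss the cocores. So $A(t_j)=I+k_jE_{v_j}Q$, and we have a presentation with matrix $A_\psi$. \qed

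\subsection{An escaping flow adapted to the spheres}

The next construction complexifies the functions $h_v$, in the spirit of Johns \cite{Jo} and Giroux \cite{Gi}. Steps 2 and 3 adapt arguments of Ma\~n\'e \cite{Ma} and Lewowicz \cite{Lew} for quasi-Anosov systems.

\begin{lemma}\label{lem adapted}
$X$ has an escaping flow whose zeros are the critical points of the $h_v$, with $\rho=0$ on the spheres. At each zero, $W^u$ and $W^s$ are transversal to the spheres through it. Near a plumbing point they are $\{p=q\}$ and $\{p=-q\}$, respectively.
\end{lemma}

\begin{proof}
Let $G=p(\eta_\alpha)$ on each $D^*\alpha$ and $G=-p(\eta_\beta)$ on each $D^*\beta$, where $p$ denotes the covector in the bundle concerned. Near a plumbing point, both formulas give $\frac12q\cdot p$ in the coordinates of $\alpha$. We have $ZG=G$, and we extend $G$ to $X$ by this equation. Its Hamiltonian field $\zeta$ commutes with $Z$, and so has a complete flow $\Phi_t$. It equals $\tilde\eta_\alpha$ on $D^*\alpha$ and $-\tilde\eta_\beta$ on $D^*\beta$. We look for a function $H$ that increases along $\zeta$.

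Near a critical point $o$, write $h_v=h_v(o)+\sum\varepsilon_iq_i^2$ with $\varepsilon_i=\pm1$. Let $\chi_o(q)$ be a cut-off function in the Morse chart, equal to $1$ near $o$. Put
\[H_0=\pm\Big(h_v(q)-\sum_o\chi_o(q)\sum_i\varepsilon_ip_i^2\Big)\quad\text{on }D^*S_v,\]
with the sign of the sphere. Near a plumbing point, both formulas give $|q|^2-|p|^2$. Near each $o$, $\zeta H_0$ is a positive multiple of $|q|^2+|p|^2$. Elsewhere it is $\eta_vh_v+O(|p|^2)$. So, on a neighborhood of the skeleton, $\zeta H_0>0$ except at the points $o$.

\smallskip
\noindent{\em Step 1 (Bounded orbits of $\zeta$ lie in the skeleton).}
Using the Liouville flow, we may assume that the orbit lies in this neighborhood. Then it converges to critical points in both directions. For a cotangent lift, the stable and unstable manifolds are the conormal bundles of those in the base. So if the orbit stays in one $D^*S_v$, the Morse--Smale condition forces it into the zero section.

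Otherwise it passes through a point $(q,p)$ of $D^*\alpha\cap D^*\beta$, where $\zeta=\frac12(q\,\partial_q-p\,\partial_p)$. By this formula, orbits can pass only from negative bundles to positive ones. So the forward orbit stays in $D^*\alpha$ and the backward orbit stays in $D^*\beta$. Suppose that $q\neq0$ and $p\neq0$. Then $q$ flows to a critical point of $h_\alpha$ that is not a minimum, and whose stable manifold has the nonzero conormal vector $p$. This critical point has index one. So $q$ lies on one of the $q$-rays, and $p\perp q$. In the same way $p$ lies on one of the $p$-rays. This contradicts \eqref{eq rays}.

\smallskip
\noindent{\em Step 2 (Uniform growth).}
Let $r:X\to[0,\infty)$ be the radial function: $r=1$ on $\partial P$, $Zr=r$, and $r=0$ on the skeleton. We claim that for some $T$,
\begin{equation}\label{eq growth}
\max(r\circ\Phi_T,\ r\circ\Phi_{-T})\geq3r.
\end{equation}
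Put $r_s=\max_{|t|\leq s}r\circ\Phi_t$. By Step 1, compactness of $\partial P$ and homogeneity, there is $s_0$ with $r_{s_0}\geq2r$. Hence $r_{s+s_0}\geq2r_s$ for all $s\geq 0$. So, off the skeleton, $r_s/r\to\infty$ uniformly, and the maximum defining $r_s$ is attained within time $s_0$ of $\pm s$. In time $s_0$, $r$ changes by a bounded factor. This proves \eqref{eq growth}.

\smallskip
\noindent{\em Step 3 (The Hamiltonian).}
Take $\epsilon$ so that $\{r\leq3\epsilon\}$ lies in the neighborhood above. Let $\nu:[0,\infty)\to[0,\infty)$ be smooth and convex, zero exactly on $[0,\epsilon]$, and affine at infinity. Put
\[H_1=\int_0^T\big(\nu\circ r\circ\Phi_t-\nu\circ r\circ\Phi_{-t}\big)\,dt.\]
This function is smooth, vanishes near the skeleton, and satisfies $ZH_1=H_1$ at infinity. By \eqref{eq growth} and convexity,
\[\zeta H_1=\nu\circ r\circ\Phi_T+\nu\circ r\circ\Phi_{-T}-2\nu(r)\geq\nu(3r)-2\nu(r)\geq\nu(r).\]
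Cut off $H_0$ between $r=2\epsilon$ and $r=3\epsilon$, and put $H=H_0+CH_1$ with $C$ large. Then $\zeta H>0$ except at the points $o$, and $\zeta H\to\infty$ at infinity.

Let $\xi$ be the Hamiltonian field of $-H/2$, and let $\rho=-G$. The field $\xi$ is complete, because $H$ is homogeneous at infinity, and $\xi\rho=-\frac12\zeta H$. No orbit joins two zeros, because $\rho$ vanishes at all of them. Near a zero the flow is $\dot q_i=\pm\varepsilon_ip_i$, $\dot p_i=\pm\varepsilon_iq_i$, and near a plumbing point it is $\dot q=p$, $\dot p=q$. This gives the required linear form and the claims about $W^u$ and $W^s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm Penner}(3)}

Use the flow of Lemma \ref{lem adapted}. Let $\Delta^u$ and $\Delta^s$ be the unions of its unstable and of its stable manifolds. On these sets $\rho$ vanishes only at the zeros, so they meet $S_v$ exactly at its $2d_v$ zeros. Of these, $d_v$ are plumbing points; call the other $d_v$ {\em inner}. Translate $S_v$ slightly off each inner zero $o$. It then meets $W^u(o)$ and $W^s(o)$ once each, at different points.

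The remaining triple points are the plumbing points. They satisfy the hypothesis of Lemma \ref{lem twist} with $L=\Delta^u$ and $L'=\Delta^s$. For $\alpha$, use the Darboux coordinates $(q-p,\,p)$, which give $c=2$. For $\beta$, use $(p-q,\,-q)$, which give $c=-2$. So, writing $v=v_j$ and $k=k_j$, the map $t_j$ has a representative in general position whose matrix acts on a vector $\hat w$ by
\begin{equation}\label{eq matrix}
\big(A(t_j)\hat w\big)_o=
\begin{cases}
\hat w_o&\text{if $o$ is not a zero of }S_v,\\
\hat w_o+ks&\text{if $o$ is an inner zero of }S_v,\\
-\hat w_o+ks&\text{if $o$ is a plumbing point of }S_v.
\end{cases}
\end{equation}
Here $s$ is the sum of $\hat w$ over the zeros of $S_v$.

\smallskip
\noindent{\em The alternating case.}
To a vector $w=(w_v)$ associate $\hat w$, equal to $w_v$ at the inner zeros of $S_v$ and to $|w_u-w_v|$ at the plumbing points of $S_u\cap S_v$. Suppose that $w>0$ and that $w_u>w_v$ for every neighbor $S_u$ of $S_v$. Then
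\[s=d_vw_v+\sum_uQ_{vu}(w_u-w_v)=(Qw)_v.\]
Put $w'=(I+kE_vQ)w$, so that $w_v'=w_v+ks$. The last two lines of \eqref{eq matrix} become $w_v'$ and $w_v'-w_u>0$. Hence $A(t_j)\hat w=\widehat{w'}$.

Now start from a positive eigenvector $w$ of $A_\psi$ and apply the factors of $A_\psi$ cyclically. After a twist along $S_u$, the entry $w_u$ exceeds the entry $w_v$ of any neighbor, and this remains true until the next twist along $S_v$. Since $\psi$ is alternating, the supposition above holds at every step. So $\hat w$ is a strictly positive eigenvector of $A=A(t_\ell)\cdots A(t_1)$ with eigenvalue $\lambda_\psi$. Thus $A$ has spectral radius $\lambda_\psi$.

To see that $A$ is primitive, read \eqref{eq matrix} as a rule for paths. A path may always remain at an inner zero, and during a twist along $S_v$ it may pass between any two distinct zeros of $S_v$. If it passes to a plumbing point of $S_u\cap S_v$, it waits there for the next twist along one of these two spheres. By alternation that twist is along $S_u$, and the path can go on to an inner zero of $S_u$. So all inner zeros are joined to one another. Within one period, each plumbing point leads to an inner zero and is reached from one. Hence $A$ is irreducible and has a positive diagonal entry, so it is primitive. We have a presentation with $\lambda=\lambda_\psi$.

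\smallskip
\noindent{\em The general case.}
Apply the $N\ell$ factors of $\psi^N$ to $\Delta^u$ one at a time. Before each step, remove the triple points by a small perturbation. Then choose the twist by Lemma \ref{lem twist}, with $L'$ ranging over $\Delta^s$ and the other spheres. Let $a_u$ be the number of points in which the current image of $\Delta^u$ meets $S_u$. A factor $\tau_{S_v}^{\pm k}$ replaces the vector $a$ by $(I+kQE_v)a$, and it adds $2kd_va_v$ intersection points with $\Delta^s$.

Initially $a\leq Qw$ for some positive eigenvector $w$ of $A_\psi$. Since $(I+kQE_v)Q=Q(I+kE_vQ)$, we have $a=O(\lambda_\psi^m)$ during the $m$-th period. So $\psi^N$ has a representative in general position whose matrix is nonzero and has entries $O(\lambda_\psi^N)$. Compose it on both sides with a fixed compactly supported Hamiltonian diffeomorphism whose matrix has all entries at least $2$. This is a presentation of $\psi^N$ with $\lambda\leq C\lambda_\psi^N$. \qed

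\end{document}
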